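\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bh}{\mathbf h}
\newcommand{\bc}{\mathbf c}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}
\title[The restriction conjecture over finite fields]{The restriction
conjecture for hypersurfaces in vector spaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier extension operator of every non-degenerate
quadratic surface in $\Fq^d$ is bounded on $L^{2d/(d-1)}$, uniformly in $q$.
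This is the critical exponent of the finite field restriction conjecture.
The result holds in all dimensions, and also for paraboloids and all
hypersurfaces of bounded degree whose Gauss map has bounded fibers.
It yields the complete range of extension estimates for quadratic surfaces
in even dimensions, and for one of the two types in odd dimensions.
The main step bounds the $L^2$ mass of an extension on the zero set of a
polynomial by the degree of the polynomial. We obtain this bound from the
hard Lefschetz theorem by a tensor power argument.
\end{abstract}

\maketitle

\section{Introduction}
Stein's restriction conjecture asserts that if $d\sigma$ is surface measure
on the unit sphere in $\mathbb R^d$ and $f$ is bounded, then
$\widehat{fd\sigma}\in L^r(\mathbb R^d)$ for every $r>\frac{2d}{d-1}$; see
\cite{Ste93}. Mockenhaupt and Tao (\cite{MT04}) posed the corresponding
problem over finite fields, where the critical exponent
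\[r_d=\frac{2d}{d-1}\]
is itself expected to be admissible. In this paper we prove that it is.

Let us fix the notation. Throughout, $q$ is an odd prime power, $d\ge2$, and
$\chi$ is a non-trivial additive character of $\Fq$. A non-empty set
$S\subset\Fq^d$ carries the uniform probability measure $d\sigma$, and
\[\widehat{fd\sigma}(m)=\frac1{\#S}\sum_{x\in S}\chi(-x\cdot m)f(x),
\qquad m\in\Fq^d.\]
The variable $m$ carries counting measure $dm$. The constants implied by
$\lesssim$ and $\approx$ never depend on $q$. Following Iosevich and Koh
(\cite{IK08}), a \emph{non-degenerate quadratic surface} is a set
\[S_j=\{x\in\Fq^d:Q(x)=j\},\]
where $Q$ is a non-degenerate quadratic form and $j\neq0$. It has
$\approx q^{d-1}$ points.

\subsection{Extension theorems and main results}
For $1\le p,r\le\infty$, let $R^*(p\to r)$ be the norm of
$f\mapsto\widehat{fd\sigma}$ from $L^p(S,d\sigma)$ to $L^r(\Fq^d,dm)$.
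Suppose that $\#S\approx q^{d-1}$ and that $S$ contains an affine subspace
of dimension $k$. By \cite{MT04}, the bound $R^*(p\to r)\lesssim1$ requires
\begin{equation}\label{nec}
r\ge\frac{2d}{d-1}\qquad\text{and}\qquad
\frac{d-k}{r}\le(d-1-k)\Big(1-\frac1p\Big).
\end{equation}

The Tomas--Stein estimate $R^*(2\to\frac{2d+2}{d-1})\lesssim1$ was proved in
\cite{MT04} for the paraboloid and in \cite{IK08} for $S_j$, and these papers
also settled the case $d=2$. In even dimensions the sharp $L^2$ estimate is
\begin{equation}\label{PX}
R^*\Big(2\to\frac{2d+4}{d}\Big)\lesssim1.
\end{equation}
Iosevich, Koh and Lewko (\cite{IKL}) obtained it for paraboloids of high even
dimension. Pham and Xue (\cite[Theorem 1.1]{PX26}) recently proved it for all
$S_j$ in all even dimensions; see \cite{PX26b} for $r=4$ in odd dimensions.
Lewko (\cite{Le19}) used Kakeya maximal estimates to pass the Tomas--Stein
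exponent for certain odd dimensional paraboloids, and showed that the
restriction conjecture for them implies Dvir's theorem (\cite{Dv09}) on Kakeya
sets. For the paraboloid in $\Fq^3$ with $q\equiv3\pmod4$ prime, a series of
papers including \cite{MT04,RS18,Le26} has led to the range $r>\frac{10}3$ of
Miao and Xie (\cite{MX26}). For $d\ge3$, all these results stop short of
$r_d$. Our first theorem reaches it.

\begin{theorem}\label{Main1}
For every non-degenerate quadratic surface $S_j\subset\Fq^d$,
\[R^*\Big(\frac{2d}{d-1}\to\frac{2d}{d-1}\Big)\le C_d.\]
Hence, for $p\ge r_d$, we have $R^*(p\to r)\lesssim1$ if and only if
$r\ge r_d$.
\end{theorem}

The proof uses only that the normals of the surface point in many directions.
For a function $f$ on $S$, put
\[Tf(m)=q^{1-d}\sum_{x\in S}\chi(-x\cdot m)f(x),\qquad
\|f\|_p^p=q^{1-d}\sum_{x\in S}|f(x)|^p.\]

\begin{theorem}\label{Main2}
Let $\Phi\in\Fq[x_1,\dots,x_d]$ have degree $b\ge2$, and let $S\subset\Fq^d$
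be a set on which $\Phi=0$ and $\nabla\Phi\ne0$. Suppose that each line
through the origin contains $\nabla\Phi(x)$ for at most $K$ points $x\in S$.
Then
\[\|Tf\|_{L^{r_d}(\Fq^d,dm)}\le C_{d,b,K}\|f\|_{r_d}.\]
\end{theorem}

Theorem \ref{Main1} is the case $\Phi=Q-j$, $K=2$. The case $K=1$ includes
every paraboloid $x_d=Q(x_1,\dots,x_{d-1})$ with $Q$ non-degenerate.

Let $k$ now be the largest dimension of an affine subspace of $S_j$. For
$x\in S_j$ and a subspace $U$, we have $x+U\subset S_j$ exactly when $U$ is
totally isotropic and $Q$-orthogonal to $x$. So $k=\frac{d-2}2$ if $d$ is
even, and $k$ is $\frac{d-1}2$ or $\frac{d-3}2$ if $d$ is odd.

\begin{corollary}\label{Range}
Suppose that $d$ is even or that $k=\frac{d-1}2$. Then
$R^*(p\to r)\lesssim1$ for the surfaces $S_j$ if and only if \eqref{nec}
holds and
\begin{equation}\label{nec2}
\frac{d-k}{r}+\frac kp\le\frac{d-1}2.
\end{equation}
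\end{corollary}

For $k=\frac{d-3}2$ these conditions are still necessary. To show that they
suffice for $p<r_d$ one needs one more estimate,
$R^*(2\to\frac{2d+6}{d+1})\lesssim1$, which we do not prove.

The next theorem is the heart of the paper. For a non-zero polynomial $R$,
let $R_\infty$ be its homogeneous part of highest degree and $\mult_mR$ its
order of vanishing at $m$. Dvir's argument rests on the fact that $R$ has at
most $\deg R$ zeros on a line whose direction is not a zero of $R_\infty$.
Extensions obey the same law, with the normals of $S$ as directions.

\begin{theorem}\label{Main3}
Let $\Phi\in\Fq[x_1,\dots,x_d]$ have degree $b\ge2$ and let
$R\in\Fb[m_1,\dots,m_d]$ be non-zero of degree $D$. If $f$ is a function on
\[\Omega=\{x\in\Fq^d:\Phi(x)=0,\ R_\infty(\nabla\Phi(x))\ne0\},\]
then
\[\sum_{m\in\Fq^d}(\mult_mR)\Big|\sum_{x\in\Omega}\chi(-x\cdot m)f(x)\Big|^2
\le2(b-1)Dq^{d-1}\sum_{x\in\Omega}|f(x)|^2.\]
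\end{theorem}

For example, $\Phi=x_1x_2-1$, $R=m_1m_2-a$ with $a\neq0$, and $f=1$ give
exactly Weil's bound $2\sqrt q$ for Kloosterman sums (\cite{We48}). What
matters for us is that $R$ is arbitrary and the dependence on $D$ is linear.

\subsection{Outline of the paper}
In the spirit of Weil's work on curves, we view Theorem \ref{Main3} as a
Cauchy--Schwarz inequality for intersection numbers. Section 2 derives the
required inequality from the hard Lefschetz theorem. Section 3 constructs the
variety to which it is applied and proves Theorem \ref{Main3}. Section 4
deduces Theorem \ref{Main2} by the polynomial method, and Section 5 proves
Corollary \ref{Range}. The last two sections use no cohomology.

\section{Classical results on $\ell$-adic cohomology and consequences}
Varieties are irreducible and defined over $\Fb$. We write $H^*$ for \'etale
cohomology with coefficients in $\Ql$, where $\ell\nmid q$, and ignore Tate
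twists. A divisor, its class, and the pull-backs of that class share one
symbol. By de Jong's theorem (\cite{dJ96}), every projective variety has a
\emph{smooth alteration}, that is, a generically finite surjection from a
smooth projective variety. By blowing up first, we can arrange that finitely
many given non-zero ideals become invertible on it, and that finitely many
given rational maps to projective varieties become morphisms.

An effective Cartier divisor $E\subset Y$ has a class in $H^2_E(Y)$
(\cite[Cycle]{De77}). Cup product with it defines the $H^*(Y)$-linear Gysin
map $E_*:H^i(E)\to H^{i+2}(Y)$. If $V\subset Y$ is closed and
$\gamma\in H^*(V)$, then
\begin{equation}\label{gysin}
\alpha|_{E\cap V}=\gamma|_{E\cap V}\quad\Longrightarrow\quad
(E_*\alpha)|_V=E\gamma.
\end{equation}
In particular $(E_*\alpha)|_E=E\alpha$, and $E\gamma=0$ if $\gamma$ vanishes
on $E\cap V$.

We use the decomposition theorem, the hard Lefschetz theorem and Artin's
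vanishing theorem in the following form. See \cite{De80} and
\cite[5.4.5, 5.4.10, 4.1.1]{BBD}.

\begin{theorem}\label{BBD}
Let $g:X\to M$ be a morphism of projective varieties with $X$ smooth, and let
$L$ be an ample class on $M$. Then
$Rg_*\Ql[\dim X]\cong\bigoplus_i\mathcal K_i[-i]$ with each $\mathcal K_i$
perverse. For $j>0$, the map
$L^j:H^{-j}(M,\mathcal K_i)\to H^j(M,\mathcal K_i)$ is bijective, and
$H^j(U,\mathcal K_i)=0$ for every affine open set $U\subset M$.
\end{theorem}

The first consequence is of a kind familiar from \cite{dCM05}.

\begin{lemma}\label{kernel}
Let $X$ be a smooth projective variety of dimension $2e$. Let $L_1$ be the
class of a globally generated line bundle, and let $L_2$ be the pull-back of
an ample $\mathbb Q$-divisor under a morphism $g:X\to M$ to a projective
variety. If $\gamma\in H^{2e-2}(X)$ and $L_1L_2\gamma=0$, then
\[\int_XL_1\,g^*\beta\,\gamma^2=0\qquad\text{for all }\beta\in H^2(M).\]
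\end{lemma}

\begin{proof}
Let $g_1:X\to\PP$ be the morphism to a projective space given by $L_1$. We
first show that $\omega=L_2\gamma$ vanishes on $g_1^{-1}(\Lambda)$ for a
general hyperplane $i:\Lambda\hookrightarrow\PP$. Apply Theorem \ref{BBD} to
$g_1$. Each component $\omega'\in H^j(\PP,\mathcal K)$ of $\omega$, with
$\mathcal K$ a perverse summand, is killed by $L_1$. If $j<0$, this forces
$\omega'=0$. If $j\ge0$, factor multiplication by $L_1$ as
\[H^j(\PP,\mathcal K)\to H^j(\Lambda,i^*\mathcal K)\to
H^{j+2}(\Lambda,i^!\mathcal K)\to H^{j+2}(\PP,\mathcal K).\]
The middle map is bijective for general $\Lambda$. Indeed,
$i^*\mathcal K\cong i^!\mathcal K[2]$ holds for the universal hyperplane,
which is smooth over $\PP$, and generic base change
(\cite[Th.\ finitude, 1.9]{De77}) applies. The last map is injective because
$H^{j+1}(\PP\setminus\Lambda,\mathcal K)=0$. So $\omega'|_\Lambda=0$, and the
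claim follows by proper base change.

Let $X'$ be a smooth alteration of a component of $g_1^{-1}(\Lambda)$. It is
enough to prove $\int_{X'}g^*\beta\,\gamma^2=0$. Apply Theorem \ref{BBD} to
$X'\to M$. The components of $\gamma|_{X'}$ lie in
$H^{-1-i}(M,\mathcal K_i)$ and are killed by $L_2$, so they vanish for
$i\ge0$. Thus $\gamma|_{X'}$ and $g^*\beta\,\gamma|_{X'}$ both come from
$\mathcal N=\bigoplus_{i\le-1}\mathcal K_i[-i]$. On such classes the
Poincar\'e pairing is induced by a morphism from
$\mathcal N\in{}^pD^{\le-1}$ to its Verdier dual, which lies in
${}^pD^{\ge1}$. Every such morphism is zero.
\end{proof}

Our Cauchy--Schwarz inequality concerns the following data. Let $Y$ be a
smooth projective variety of dimension $2n$, $n\ge2$, with two morphisms to
projective spaces $\PP_1,\PP_2$. Let $h_1,h_2$ be the two hyperplane classes.
Let $G_1\subset\PP_1$ and $G_2\subset\PP_2$ be finite sets whose
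scheme-theoretic inverse images are Cartier divisors
$E=\sum_{a\in G_1}E_a$ and $F=\sum_{c\in G_2}F_c$. Note that $h_1|_E=0$ and
$h_2|_F=0$. Finally, let
\[\alpha_i\in H^{2n-2-2i}(E),\quad\beta_i\in H^{2n-2-2i}(F)\quad(i=0,1),
\qquad A=E_*\alpha_0,\quad B=F_*\beta_0.\]

\begin{lemma}\label{key}
Suppose that, for rational numbers $\kappa_1,\kappa_2>0$ and $\lambda_c$,
\begin{enumerate}
\item[(i)] $h_2A=0$ and $h_1B=0$;
\item[(ii)] $h_2(\alpha_0+E\alpha_1)=-\kappa_1A|_E$ and
$h_1(\beta_0+F\beta_1)=-\kappa_2B|_F$;
\item[(iii)] $A|_E=B|_E$, and $A|_{F_c}=\lambda_cB|_{F_c}$ for all
$c\in G_2$;
\item[(iv)] $\int_YAB\ne0$.
\end{enumerate}
Then $\lambda_c\le1$ for some $c\in G_2$.
\end{lemma}

\subsection{Proof of Lemma \ref{key}}
Deducing positivity from hard Lefschetz by moving the polarization is a known
idea (\cite{Mc93,dCM05}). Here only rational polarizations are available. We
shall find one that violates Lemma \ref{kernel} on a high power of $Y$.

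Assume that every $\lambda_c>1$. Then (iii) shows that $A$ and $B$ vanish on
$E\cap F$. Fix an integer $k\ge2$ such that the ideal sheaves of $G_1$ and
$G_2$, twisted by $\mathcal O(k-1)$, are globally generated. For
$\bc=(c_1,\dots,c_N)\in G_2^N$, put
\[\lambda_\bc=\prod_i\lambda_{c_i},\qquad
w_\bc=k^2N^2\kappa_1\kappa_2/\lambda_\bc.\]
Choose $N\ge2$ so large that $w_\bc\le1$ for all $\bc$.

Let $X\to Y^N$ be a smooth alteration on which the inverse images of
$G_1^N\subset(\PP_1)^N$ and $G_2^N\subset(\PP_2)^N$ are Cartier divisors $\bE$
and $\bF=\sum_\bc\bF_\bc$. A superscript $(i)$ denotes pull-back from the
$i$th factor. Put $B_c=(F_c)_*\beta_0$ and
\[\bh_\nu=\sum_ih_\nu^{(i)},\qquad\bA=\prod_iA^{(i)},\qquad
\bB_\bc=\prod_iB_{c_i}^{(i)},\qquad\bB=\sum_\bc\bB_\bc=\prod_iB^{(i)},\]
\[L_1=k\bh_1-\bE,\qquad L_2=k\bh_2-\sum_\bc w_\bc\bF_\bc.\]
The class $L_1$ is globally generated. The class $L_2$ comes from the blow-up
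$M$ of $(\PP_2)^N$ along $G_2^N$, and it is ample there. To see this, note
that $(k-1)\bh_2-\bF$ is globally generated on $M$. So for
$0\le w'_\bc\le1$, the class $(k-1)\bh_2-\sum w'_\bc\bF_\bc$ has non-negative
degree on curves not contained in $\bF$, and clearly also on curves in $\bF$.
For small $\epsilon>0$, $L_2$ is the sum of such a nef class and the ample
class $\bh_2-\epsilon\bF$.

Next we express $\bA$ through $\bE$. Write $E^{(i)}=\bE+E_i'$. The divisors
$E_i'$ are effective and have no common point, so the product of their classes
with supports is zero. Expanding $\prod_i(\bE+E_i')$ in cohomology with
supports gives
\[\bA=\bE_*\Big(U(\bE)\prod_i\alpha_0^{(i)}\Big),\qquad
U(z)=\frac{\prod_iE^{(i)}-\prod_i(E^{(i)}-z)}{z}.\]
Let $V(z)=\prod_i(E^{(i)}-z)(\alpha_0^{(i)}-z\alpha_1^{(i)})$. The polynomial
$(V(0)-V(z))/z$ differs from $U(z)\prod_i\alpha_0^{(i)}$ by a multiple of
$\prod_i(E^{(i)}-z)$, so the two agree at $z=\bE$. Its constant term is
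\[\boldsymbol\alpha=\sum_i(\alpha_0+E\alpha_1)^{(i)}\prod_{l\ne i}A^{(l)}
\in H^*(\bE).\]
Hence there is a class $\gamma_0\in H^{2nN-2}(X)$ in the image of $\bE_*$ with
$-\bE\gamma_0=\bA-\bE_*\boldsymbol\alpha$. Since $\bh_1|_\bE=0$, this is the
first of the identities
\begin{equation}\label{divide}
L_1\gamma_0=\bA-\bE_*\boldsymbol\alpha,\qquad
-\bF_\bc\gamma_\bc=\bB_\bc-(\bF_\bc)_*\boldsymbol\beta.
\end{equation}
The second is obtained in the same way, with $\gamma_\bc$ in the image of
$(\bF_\bc)_*$ and
$\boldsymbol\beta=\sum_i(\beta_0+F\beta_1)^{(i)}\prod_{l\ne i}B^{(l)}$.

By (i) and (ii), we have $\bh_2\bA=\bh_1\bB=0$,
$\bh_2\boldsymbol\alpha=-N\kappa_1\bA|_\bE$ and
$\bh_1\boldsymbol\beta=-N\kappa_2\bB|_\bF$. As $N\ge2$, both
$\boldsymbol\alpha$ and $\boldsymbol\beta$ vanish on $\bE\cap\bF$. So
\eqref{divide} and (iii) give
\begin{gather*}
\bh_2L_1\gamma_0=N\kappa_1\bE\bA,\qquad
\bF_\bc L_1\gamma_0=\lambda_\bc\bF_\bc\bB,\\
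-\bF_\bc L_1\gamma_\bc=L_1\bB_\bc+kN\kappa_2\bF_\bc\bB.
\end{gather*}
Define $\gamma=\gamma_0+kN\kappa_1\sum_\bc w_\bc^{-1}\gamma_\bc$. The divisors
$\bF_\bc$ are disjoint, so the choice of $w_\bc$ yields
\begin{equation}\label{FL}
w_\bc\bF_\bc L_1\gamma=-kN\kappa_1L_1\bB_\bc.
\end{equation}
Since $\bh_2\gamma_\bc=0$, it follows that
\[L_1L_2\gamma=kN\kappa_1(\bE\bA+L_1\bB)=kN\kappa_1\bE(\bA-\bB)=0.\]
Lemma \ref{kernel} with $\beta=\bF_\bc$, together with \eqref{FL}, now shows
that $\int_X\bB_\bc L_1\gamma=0$ for every $\bc$.

On the other hand, $\bB_\bc$ restricts to $\bB$ on $\bF_\bc$ and to zero on
the rest of $\bF$. Because $\bh_1\bB=0$ and $\bB|_{\bE\cap\bF}=0$, the class
$L_1\bB_\bc$ vanishes on $\bF$, and so it kills every $\gamma_{\bc'}$. Also
$\bE_*\boldsymbol\alpha$ vanishes on $\bF$, so it kills $\bB_\bc$. Therefore
\[0=\int_X\bB_\bc L_1\gamma_0=\int_X\bB_\bc\bA
=\deg(X/Y^N)\prod_i\int_YAB_{c_i}.\]
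Taking $\bc=(c,\dots,c)$ gives $\int_YAB_c=0$ for all $c$, contrary to (iv).
\qed

\subsection{Two elementary identities}
Let $s_n$ be the complete homogeneous symmetric polynomial of degree $n$.
Thus $s_n(z,z')=zs_{n-1}(z,z')+z'^n$. On the point-hyperplane incidence
variety in $\PP^n\times(\PP^n)^*$, with hyperplane classes $h,h'$, we have
\begin{equation}\label{flag}
s_n(h,-h')=0.
\end{equation}
Indeed, up to sign this is the top Chern class of
$\Omega^1_{\PP^n}(h+h')$, which has a nowhere vanishing section there.

Secondly, let $V$ be a complete intersection in a projective space, of
dimension $e\ge1$ and degree $\delta$, with irreducible support. Suppose that
the tangent cones of the defining hypersurfaces at $a\in V$ meet properly, and
let $\mu$ be the product of their degrees. Blow up $a$, with exceptional
divisor $E_a$. On the intersection of the strict transforms of the
hypersurfaces,
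\begin{equation}\label{point}
E_a(-E_a)^{e-1}=\frac\mu\delta\,h^e.
\end{equation}
Indeed, that intersection is irreducible of dimension $e$, so its $H^{2e}$ is
one dimensional, and $E_a(-E_a)^{e-1}$ and $h^e$ have degrees $\mu$ and
$\delta$ on it.

\section{An incidence theorem and the proof of Theorem \ref{Main3}}
Degrees and multiplicities add over the factors of $R$, and $R_\infty$ is
multiplicative. So we may assume that $R$ is irreducible. Put
$\mu(m)=\mult_mR$. Let $\mathcal V$ be the space of real functions $\varphi$
on $\Fq\times\Omega$ with $\sum_\tau\varphi(\tau,x)=0$ for all $x$. We regard
$\varphi$ as a weight on the hyperplanes $\tau+m\cdot x+t=0$, and sum it over
those which pass through $(m,t)$:
\[J\varphi(m,t)=\sum_{x\in\Omega}\varphi(-m\cdot x-t,x).\]

\begin{theorem}\label{incidence}
For every $\varphi\in\mathcal V$,
\[\sum_{m,t}\mu(m)|J\varphi(m,t)|^2\le
2(b-1)Dq^{d-1}\sum_{\tau,x}\varphi(\tau,x)^2.\]
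\end{theorem}

Theorem \ref{Main3} follows by applying this to the real and imaginary parts
of $\chi(\tau)f(x)$. The rest of this section proves Theorem \ref{incidence}.

Since $\sum_tJ\varphi(m,t)=0$, the symmetric operator $\Gamma=J^*\mu J$
preserves $\mathcal V$. Suppose that it has an eigenvalue greater than
$2(b-1)Dq^{d-1}$ on $\mathcal V$. Approximating an eigenvector by a rational
vector of $\mathcal V$ with the same support, we find a non-zero rational
$\varphi\in\mathcal V$ with
\begin{equation}\label{large}
\frac{\Gamma\varphi}{2(b-1)Dq^{d-1}\varphi}>1
\qquad\text{on the support of }\varphi.
\end{equation}
We shall contradict Lemma \ref{key}, with $n=d+1$.

\subsection{The variety}
We add two variables in order to give all relevant points the same tangent
cone. Let $\PP_1,\PP_2$ be dual copies of $\PP^{n+2}$, with coordinates and
pairing
\begin{gather*}
v=(v_0:m:t:y:y'),\qquad\xi=(\tau:x:x_0:\eta:\eta'),\\
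v\cdot\xi=v_0\tau+m\cdot x+tx_0+y\eta+y'\eta'.
\end{gather*}
A point is \emph{rational} if it is defined over $\Fq$.

Choose $e\in\Fb^d$ such that, at each $m\in\Fq^d$, the lowest homogeneous term
of the Taylor expansion of $R$ is non-zero on $e$. Define $R^+$ by
\[R^+(m,z^2)=R(m+ze)R(m-ze),\]
and let $Z\subset\PP_1$ be given by the homogenization of $R^+(m,y)$. Its
support is irreducible, because $\{R^+=0\}$ is the image of
$\{R=0\}\times\mathbb A^1$ under $(m,z)\mapsto(m-ze,z^2)$. It has degree $2D$,
and it meets $v_0=0$ in the set $R_\infty(m)=0$. Let
\[G_1=\{(1:m:t:0:y'):m\in\Fq^d,\ R(m)=0,\ t,y'\in\Fq\}.\]
For $a\in G_1$ write $\mu(a)=\mu(m)$. The tangent cone of $Z$ at $a$ is
$y^{\mu(a)}=0$. Indeed, $R^+(m,z^2)$ vanishes there to order $2\mu(a)$, and
the coefficient of $z^{2\mu(a)}$ is non-zero by the choice of $e$.

Put $\zeta=(x,x_0)$ and let $\widetilde\Phi(\zeta)$ be the homogenization of
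$\Phi$. The irreducible equation
\[\widetilde\Phi(\zeta)+\eta^{b-1}\eta'=0\]
defines a hypersurface $W_0\subset\PP^{n+1}$ and a cone $W\subset\PP_2$ over
it. Let
\[G_2=\{(\tau:x:1:\eta:0):\varphi(\tau,x)\ne0,\ \eta\in\Fq\},\]
and write $\varphi(c)=\varphi(\tau,x)$ for $c\in G_2$. Each $c\in G_2$ is a
smooth point of $W$. The tangent hyperplane at $c$ is a rational point
$\nu_c=(0:\nabla\Phi(x):*:0:*)$ of $\PP_1$. By the definition of $\Omega$,
\begin{equation}\label{good}
\nu_c\notin Z.
\end{equation}
For $a\in G_1$ and $c\in G_2$, the sections $W\cap a^\perp$ and
$Z\cap c^\perp$ are irreducible, as one sees by solving for $\tau$ and $t$.

For rational $a\in\PP_1$, put $u(a)=\sum_{c\in G_2,\,a\cdot c=0}\varphi(c)$.
Summing in $\tau$ shows that $u=0$ where $v_0=0$. Summing in $\eta$ shows that
$u(1:m:t:y:y')$ is $0$ for $y\ne0$ and is $qJ\varphi(m,t)$ for $y=0$. Thus $u$
vanishes at the rational points of $Z\setminus G_1$, and
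\begin{equation}\label{sums}
\sum_{c\in G_2}\varphi(c)=0,\quad\sum_{a\in G_1}\mu(a)u(a)=0,\quad
\sum_{a\in G_1\cap c^\perp}\mu(a)u(a)=q^2\Gamma\varphi(\tau,x).
\end{equation}

Let $v^q$ be the image of $v$ under Frobenius, and consider the equations
\begin{equation}\label{DL}
v\cdot\xi=0,\qquad v^q\cdot\xi=0.
\end{equation}
(In $\PP_1\times\PP_2$ they define a Frobenius incidence variety; see
\cite{Sh12}.) For each $v\in Z$, their solutions in $W$ form a set of
dimension at least $n-1$. So there is a closed subvariety
$Y_0\subset Z\times W$ of dimension $2n$ which dominates $Z$ and satisfies
\eqref{DL}. Let $Y$ be a smooth alteration of $Y_0$ on which the inverse
images of all rational points $a\in\PP_1$, $c\in\PP_2$ are Cartier divisors
$E_a,F_c$, possibly empty, and on which the map $\rho$ of \eqref{rho} below is
a morphism. Since $Y_0$ dominates $Z$,
\begin{equation}\label{dominant}
\int_Yh_1^{n+1}h_2^{n-1}>0.
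\end{equation}

\subsection{The class $B$}
Fix $c\in G_2$. Near a point of $F_c$ write $\xi=c+\delta\theta$ in a
rational affine chart, where $\delta$ is an equation of $F_c$ and the vector
$\theta$ does not vanish. Since $0=v^q\cdot\xi-(v\cdot\xi)^q=
v^q\cdot(\delta\theta-\delta^q\theta^q)$,
\begin{equation}\label{theta}
v^q\cdot\theta=0\qquad\text{on }F_c.
\end{equation}
On $F_c$, the vector $\theta$ defines a morphism to $\PP(\nu_c^\perp/c)=\PP^n$
with hyperplane class $-F_c$. By \eqref{good}, $v^q\ne\nu_c$ everywhere, so
$v^q$ defines a morphism to the dual space $\PP(c^\perp/\nu_c)$ with
hyperplane class $qh_1$. Now \eqref{flag} gives
\begin{equation}\label{Frel}
s_n(F_c,qh_1)=0\qquad\text{on }F_c.
\end{equation}
Define $\beta_i=\varphi(c)s_{n-1-i}(-F_c,-qh_1)$ on $F_c$. Then, on $F_c$,
\begin{equation}\label{BF}
B|_{F_c}=\varphi(c)(-qh_1)^n,\qquad
\beta_0+F\beta_1=\varphi(c)(-qh_1)^{n-1},
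\end{equation}
and $qh_1\beta_0=\varphi(c)(-F_c)^n$. So the second half of (ii) holds with
$\kappa_2=1/q$. The second half of (i) follows from \eqref{point} for $W$ and
\eqref{sums}:
\[qh_1B=\sum_c\varphi(c)F_c(-F_c)^n=\frac1bh_2^{n+1}\sum_c\varphi(c)=0.\]

There is no analogue of \eqref{good} for the points of $G_1$, so the analogue
of \eqref{Frel} may fail on $E_a$. It does hold after summation against $u$.

\begin{lemma}\label{recip}
We have $\sum_{a\in G_1}u(a)E_a\,s_n(-E_a,-h_2)=0$ in $H^*(Y)$.
\end{lemma}

\begin{proof}
Let $E^+$ be the sum of $E_a$ over all rational $a$, and put $h=qh_1-E^+$.
Away from $E^+$, the vectors $v,v^q$ span a rank two subbundle $\mathcal L$ of
the trivial bundle of rank $n+3$. It extends across $E_a$ with frame $v$ and
$\omega=(v-v^q)/\epsilon$, where $\epsilon$ is an equation of $E_a$ and we use
a rational affine chart. The Chern roots of $\mathcal L^*$ are $h_1$ and $h$,
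and $\xi$ annihilates $\mathcal L$.

Fix $c\in G_2$ and let
$\Delta=\operatorname{div}(v\cdot c)-\sum_{a\cdot c=0}E_a$, the pull-back of
the strict transform of $c^\perp$. It has the equation $v\cdot c$ away from
$E^+$. Near $E_a$ with $a\cdot c=0$ it has the equation $\omega\cdot c$,
because $\epsilon\,\omega\cdot c=v\cdot c-(v\cdot c)^q$. Hence
$\mathcal L\subset c^\perp$ on $\Delta$. Near $F_c$ we have
$v\cdot c=-\delta\,v\cdot\theta$ and $\omega\cdot c=-\delta\,\omega\cdot\theta$.
So $\Delta'=\Delta-F_c$ is effective, with equation $v\cdot\theta$ or
$\omega\cdot\theta$ respectively. Together with \eqref{theta}, this shows that
$\theta$ annihilates $\mathcal L$ on $\Delta'\cap F_c$.

It follows that $\xi|_{c^\perp}$, divided by the equation of $F_c$, is a
nowhere vanishing section of the rank $n$ bundle
$(c^\perp/\mathcal L)^*\otimes\mathcal O(h_2-F_c)$ on the support of
$\Delta'$. The top Chern class of this bundle is
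$(-1)^ns_n(h_1,h,F_c-h_2)$, so
\[(\Delta-F_c)\,s_n(h_1,h,F_c-h_2)=0.\]
Put $P=s_n(h_1,h,-h_2)$. Since $F_ch_2=0$, the second factor equals
$P+F_cs_{n-1}(h_1,h,F_c)$. Since $F_c$ misses $E_a$ unless $a\cdot c=0$, we
have $\Delta F_c=(h_1-E^+)F_c$. Therefore
\[\Delta P=F_c\big[s_n(h_1,h,F_c)-(h_1-E^+)s_{n-1}(h_1,h,F_c)\big].\]
The bracket is the coefficient of $z^n$ in
\[\frac{1-(h_1-E^+)z}{(1-h_1z)(1-(qh_1-E^+)z)(1-F_cz)}
=\frac1{(1-qh_1z)(1-F_cz)},\]
where we used $h_1E^+=0$. So $\Delta P=F_cs_n(F_c,qh_1)=0$ by \eqref{Frel}.
In other words, $h_1P=\sum_{a\cdot c=0}E_aP$. Multiply by $\varphi(c)$, sum
over $c$, and note that $E_aP=E_as_n(-E_a,-h_2)$.
\end{proof}

\subsection{A model for the divisors $E_a$}
Give $\PP^n$ the coordinates $(w:w')$, $w\in\mathbb A^n$, and from now on let
$h$ be its hyperplane class. Let
\[I=\{w\cdot\zeta+w'\eta'=0\}\subset\PP^n\times W_0.\]
Write $h_2$ for the hyperplane class of $W_0$ and $\varpi=h_2^n/b$ for its
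point class. Let $o\in W_0$ be the smooth point $\zeta=0$, $\eta'=0$. Over
$W_0\setminus\{o\}$, $I$ is a $\PP^{n-1}$-bundle, and the fiber over $o$ has
dimension $n$. So $I$ is irreducible of dimension $2n-1$. In the chart
$\eta=1$ its equation is $w\cdot\zeta-w'\widetilde\Phi(\zeta)=0$. Hence its
only singular point over $o$ is $o'=((0:1),o)$, an ordinary double point. Let
$\mathcal B$ be the blow-up of $\PP^n\times W_0$ at $o'$. The strict
transform $I'\subset\mathcal B$ of $I$ is smooth along its fiber over $o$.

In the chart $v_0=1$ write $v-v^q=(0,w,y-y^q,w')$. This defines a rational map
\begin{equation}\label{rho}
\rho:Y_0\dashrightarrow\mathcal B,\qquad
\rho(v,\xi)=\big((w:w'),(\zeta:\eta:\eta')\big).
\end{equation}

\begin{lemma}\label{model}
For $a\in G_1$, we have $\rho(E_a)\subset I'$, and $\rho^*h=-E_a$,
$\rho^*h_2=h_2$ on $E_a$.
\end{lemma}

\begin{proof}
The last assertion holds because $a^\perp$ misses the vertex of $W$. For the
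others, take a formal arc in $Y$ centered at a given point of $E_a$, on which
$w$ and $w'$ are not identically zero. Let $|\cdot|$ be the associated
non-archimedean absolute value, with the maximum norm on vectors. Along the
arc, $v=a+(0,m_1,t_1,y,y_1')$ with all increments of absolute value less than
$1$. Thus $|w|=|(m_1,t_1)|<1$, $|w'|<1$ and $|y-y^q|=|y|$.

If $m$ is the $m$-coordinate of $a$, then $R(m+m_1+ze)=0$ for some square
root $z$ of $y$. If $|z|>|m_1|$, the left side would have absolute value
$|z|^{\mu(a)}\neq0$ by the choice of $e$. Hence
\begin{equation}\label{tangent}
|y-y^q|\le|w|^2.
\end{equation}
So the coordinates of $(w,w')$ generate the ideal of $E_a$ near $E_a$, which
gives $\rho^*h=-E_a$ there. By \eqref{DL},
$w\cdot\zeta+w'\eta'=-(y-y^q)\eta$, so \eqref{tangent} shows that the center
of the arc maps into $I$. If it maps to $o'$, normalize $\eta=1$. Then
\[|(w/w')\cdot\zeta-\widetilde\Phi(\zeta)|\le|w'|\,|w/w'|^2<|(w/w',\zeta)|^2.\]
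This says that the center of the arc in $\mathcal B$ lies on $I'$.
\end{proof}

\begin{lemma}\label{classes}
There are classes $\psi_i\in H^{2n-2-2i}(I')$, $i=0,1$, such that
\begin{align}
-h\psi_0&=(-1)^n(b-1)\varpi,&
h_2(\psi_0-h\psi_1)&=(-1)^{n-1}b\varpi,\label{psi1}\\
h_2\psi_0&=h^n-s_n(h,-h_2),&h_2^n\psi_0&=h^nh_2^{n-1},\label{psi2}
\end{align}
and $\psi_0=h^{n-1}$ on the fiber over each point of $W_0\setminus\{o\}$.
\end{lemma}

\begin{proof}
Let $\pi:I''\to I'$ be the closure of the graph of the projection
$(\zeta:\eta')$ from $o$, and let $h_3$ be the corresponding hyperplane class.
On the blow-up of $W_0$ at $o$, and hence on $I''$, we have $h_2h_3=h_2^2$ and
$h_3^n=(b-1)\varpi$. By \eqref{flag}, $s_n(h,-h_3)=0$ on $I''$. These
relations show that the classes $s_{n-1-i}(h,-h_3)$ have all the stated
properties on $I''$.

The cone $\mathcal C$ of $\Ql\to R\pi_*\Ql$ is supported on the fiber of $I'$
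over $o$. So the obstruction $\mathcal C\to\Ql[1]$ to a splitting can be
computed on a smooth neighborhood of that fiber, where it vanishes by
Poincar\'e duality. A splitting gives an $H^*(I')$-linear map
$\pi_*:H^*(I'')\to H^*(I')$ with $\pi_*1=1$, which does not change
restrictions to the part over $W_0\setminus\{o\}$. Take
$\psi_i=\pi_*s_{n-1-i}(h,-h_3)$.
\end{proof}

\subsection{The class $A$ and the proof of Theorem \ref{incidence}}
On $E_a$, $a\in G_1$, define
\[\alpha_i=\frac{(-1)^nu(a)}{b-1}\,\rho^*\psi_i.\]
By \eqref{psi1}, $A|_{E_a}=u(a)h_2^n/b$, and the first half of (ii) holds
with $\kappa_1=b/(b-1)$. By \eqref{psi2}, Lemma \ref{recip}, \eqref{point} for
$Z$, and \eqref{sums},
\[(-1)^n(b-1)h_2A=\sum_{a\in G_1}u(a)E_a(-E_a)^n
=\frac{h_1^{n+1}}{2D}\sum_{a\in G_1}\mu(a)u(a)=0.\]
This completes (i) and (ii).

For (iii), recall that $E_a\cap F_c$ is empty unless $a\cdot c=0$. If
$a\cdot c=0$, then \eqref{theta} shows that $E_a$ maps into the strict
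transforms of $W$ and $a^\perp$ in the blow-up at $c$. Their tangent
hyperplanes differ by \eqref{good}. So \eqref{point} gives
\[B|_{E_a}=\sum_{c\in G_2\cap a^\perp}\varphi(c)F_c(-F_c)^{n-1}
=u(a)h_2^n/b=A|_{E_a}.\]
Likewise $F_c$ maps into the strict transforms of $Z$ and $c^\perp$ in the
blow-up at $a$, because $F_c\le\Delta$ in the proof of Lemma \ref{recip}.
Their tangent cones meet properly, as $c^\perp$ is not the hyperplane $y=0$.
On $E_a\cap F_c$ we have $\rho^*\psi_0=(-E_a)^{n-1}$. So \eqref{gysin},
\eqref{point} and \eqref{sums} give
\[A|_{F_c}=\frac{(-1)^n}{b-1}\sum_{a\in G_1\cap c^\perp}u(a)E_a(-E_a)^{n-1}
=\frac{q^2\Gamma\varphi(\tau,x)}{2(b-1)D}(-h_1)^n.\]
Comparing with \eqref{BF}, and recalling that $n=d+1$, we obtain (iii) with
\[\lambda_c=\frac{\Gamma\varphi(\tau,x)}{2(b-1)Dq^{d-1}\varphi(\tau,x)}.\]

Finally, by \eqref{psi2} and \eqref{point},
\begin{align*}
(-1)^nb(b-1)\int_YAB&=\sum_{a\in G_1}u(a)^2\int_YE_a(-E_a)^nh_2^{n-1}\\
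&=\frac1{2D}\sum_{a\in G_1}\mu(a)u(a)^2\int_Yh_1^{n+1}h_2^{n-1}.
\end{align*}
This is positive by \eqref{dominant}, since \eqref{large} and \eqref{sums}
show that $u$ is not identically zero on $G_1$. So (iv) holds. Lemma \ref{key}
now gives some $\lambda_c\le1$, which contradicts \eqref{large}. Theorems
\ref{incidence} and \ref{Main3} are proved. \qed

\section{Proof of the endpoint estimate (Theorem \ref{Main2})}
In this section $r=r_d$, constants may depend on $d,b,K$, and the
\emph{measure} of a subset of $S$ is $q^{1-d}$ times its cardinality. The
hypothesis on the gradients shows that $S$ has measure $\lesssim1$. The choice
of polynomials is modeled on the proof of the Kakeya maximal estimate by
Ellenberg, Oberlin and Tao (\cite{EOT10}). We count monomials in the manner of
Nie and Wang (\cite{NW15}).

\begin{lemma}\label{poly}
Let $\mu:\Fq^d\to\mathbb Z_{\ge0}$ and let $1\le l\le q$ be an integer.
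Suppose that $M=\sum_m\mu(m)^d<l^d$. Then there is a polynomial $R$ over $\Fb$
of degree $dl$ such that $\mult_mR\ge\mu(m)$ for all $m$, and $R_\infty$ has
at most $d(q/l)^{d-1}M$ zeros in $\Fq^d\setminus\{0\}$.
\end{lemma}

\begin{proof}
The polynomials with the required multiplicities form an ideal of codimension
at most $M$. Their leading forms span a homogeneous ideal $\mathcal I$ of the
same codimension. As $M<l^d$, it contains a non-zero form of degree $dl$. Let
$V$ be the set of common zeros in $\Fq^d\setminus\{0\}$ of its forms of degree
$dl$. Since $\Fb$ is infinite, one of these forms has no other zero in
$\Fq^d\setminus\{0\}$. So it suffices to bound $\#V$.

Multiplying by monomials, we see that the forms of lower degree in
$\mathcal I$ also vanish on $V$. So the polynomials of degree at most $dl$
span a space of functions on $V$ of dimension at most $M$. Fix a monomial
order, and let $\mathcal D\subset[0,q)^d$ be the set of exponents of the
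standard monomials of the ideal of $V$. This set is closed under decreasing
coordinates, and its monomials form a basis of the functions on $V$. Hence
$\#(\mathcal D\cap[0,l)^d)\le M<l^d$, and every element of $\mathcal D$ has a
coordinate less than $l$. In a subset of $[0,q)^d$ closed under decreasing
coordinates, restricting one coordinate to $[0,l)$ retains at least the
fraction $l/q$ of the elements. Thus at most $(q/l)^{d-1}M$ elements of
$\mathcal D$ have a given coordinate less than $l$.
\end{proof}

\begin{lemma}\label{local}
Suppose that $|f|\le1$ and that the support of $f$ has measure at most
$\beta>0$. Then for every non-empty $G\subset\Fq^d$,
\[\|Tf\|_{L^r(G)}\lesssim\beta^{1/2}+\beta^{1/r}
\Big(\frac{\#G}{\beta q^d}\Big)^{\epsilon},\qquad\epsilon=\frac1{2d(2d-1)}.\]
\end{lemma}

\begin{proof}
The exponent dual to $r/2$ is $d$. So we must bound $\sum_mw|Tf|^2$ for
$w\ge0$ supported on $G$ with $\sum_mw^d=1$. Put $\gamma=(\#G)^{1/d}$. We
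claim that for each $\lambda\ge4$ there is a set $V_\lambda\subset S$ of
measure
\begin{equation}\label{bad}
\lesssim\lambda^{-d}\min(1,\lambda\gamma/q)\le\lambda^{1/2-d}(\gamma/q)^{1/2}
\end{equation}
such that $\sum_mw|Tg|^2\lesssim\lambda\|g\|_2^2$ whenever $g$ vanishes on
$V_\lambda$.

Let $t=\max(1/\gamma,\lambda/q)$. If $t>\lambda/q$, apply Lemma \ref{poly}
with $\mu=\lceil w/t\rceil$ and $l=\lfloor\lambda/t\rfloor$. This is allowed
because $M\le(2\gamma)^d$ and $3\gamma\le l\le q$. If $t=\lambda/q$, apply it
with $\mu=\lfloor w/t\rfloor$ and $l=q$, and multiply the result by
$\sum_ic_i(m_i^q-m_i)$, where the $c_i\in\Fb$ are linearly independent over
$\Fq$. This factor vanishes on $\Fq^d$, and its leading form has no zero in
$\Fq^d\setminus\{0\}$. In both cases we get a polynomial $R$ of degree
$\lesssim\lambda/t$ with $w(m)\le t\mult_mR$, such that $R_\infty$ has
$\lesssim(q/\lambda)^{d-1}t^{-1}$ zeros in $\Fq^d\setminus\{0\}$. The set
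$V_\lambda=\{x\in S:R_\infty(\nabla\Phi(x))=0\}$ therefore has measure
$\lesssim\lambda^{1-d}(tq)^{-1}$, which is \eqref{bad}. Theorem \ref{Main3}
gives the rest of the claim.

Now let $\lambda_i=2^i\lambda_0$, where
\[\lambda_0=4+\big(\beta^{-1}(\gamma/q)^{1/2}\big)^{\frac2{2d-1}}
=4+\beta^{-1/d}\Big(\frac{\#G}{\beta q^d}\Big)^{2\epsilon}.\]
The set $V_{\lambda_i}$ has measure $\lesssim2^{(1/2-d)i}\beta$, so it is
empty for large $i$. Split $f$ according to the least $i\ge0$ with
$x\notin V_{\lambda_i}$. The triangle inequality gives
\[\Big(\sum_mw|Tf|^2\Big)^{1/2}\lesssim
\sum_{i\ge0}\big(\lambda_i2^{(1/2-d)i}\beta\big)^{1/2}
\lesssim(\lambda_0\beta)^{1/2}.\]
Since $\frac12-\frac1{2d}=\frac1r$, this is the stated bound.
\end{proof}

We now prove Theorem \ref{Main2}. Let $\|f\|_r=1$ and
$\|g\|_{L^{r'}(dm)}=1$, where $r'$ is the exponent dual to $r$. List the
points of $S$ in order of decreasing $|f|$, and let $f_i$, $i\ge0$, be the
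restriction of $f$ to the points with position in $[2^i,2^{i+1})$. Define
$g_j$ from $g$ in the same way. Put
\[\beta_i=2^iq^{1-d},\quad a_i=\beta_i^{1/r}\|f_i\|_\infty,\quad
b_j=2^{j/r'}\|g_j\|_\infty,\quad
\theta_{ij}=\frac{2^j}{\beta_iq^d}=\frac{2^{j-i}}q.\]
Then $\sum a_i^r\lesssim1$ and $\sum b_j^{r'}\lesssim1$, and only indices
with $\beta_i\lesssim1$ occur.

By Plancherel's theorem, $\|Tf_i\|_{L^2(dm)}=q^{1/2}\|f_i\|_2$. So for all
$i,j$,
\[|\langle Tf_i,g_j\rangle|\le a_ib_j\theta_{ij}^{-1/(2d)}.\]
Let $J_i=\{j:\theta_{ij}^\epsilon\le\beta_i^{1/(2d)}\}$. For $j\notin J_i$,
Lemma \ref{local} gives
$|\langle Tf_i,g_j\rangle|\lesssim a_ib_j\theta_{ij}^\epsilon$. The set $J_i$
is an initial segment, so one application of Lemma \ref{local} to the union
of the supports of the $g_j$, $j\in J_i$, gives
\[\Big|\Big\langle Tf_i,\sum_{j\in J_i}g_j\Big\rangle\Big|
\lesssim a_i\beta_i^{1/(2d)}.\]
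Altogether,
\[|\langle Tf,g\rangle|\lesssim\sum_ia_i\beta_i^{1/(2d)}+
\sum_{i,j}a_ib_j\min\big(\theta_{ij}^\epsilon,\theta_{ij}^{-1/(2d)}\big).\]
The first sum is $\lesssim1$, by comparison with a geometric series. The
kernel of the second depends only on $j-i$ and is summable uniformly in $q$,
so that sum is $\lesssim1$ by Young's inequality. This proves Theorem
\ref{Main2}, and with it Theorem \ref{Main1}. \qed

\section{Necessary conditions and the proof of Corollary \ref{Range}}
The conditions \eqref{nec} are necessary by \cite{MT04}. In particular $r>2$.
For \eqref{nec2}, let $x+U\subset S_j$ with $\dim U=k$. Let $U^\perp$ be the
$Q$-orthogonal complement of $U$, and let $f$ be the characteristic function
of $S_j\cap U^\perp$. This set is the inverse image of a non-empty level set
$Q=j$ in the non-degenerate space $U^\perp/U$, so it has
$\approx q^{d-1-k}$ points. Hence
\[\|f\|_{L^p(S_j,d\sigma)}\approx q^{-k/p},\qquad
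\|\widehat{fd\sigma}\|_{L^2(\Fq^d,dm)}\approx q^{(1-k)/2}.\]
Since $f$ is invariant under translation by $U$, the support of
$\widehat{fd\sigma}$ has at most $q^{d-k}$ points. By H\"older's inequality,
\[\|\widehat{fd\sigma}\|_{L^r(\Fq^d,dm)}\gtrsim
q^{\frac{1-k}2+(d-k)(\frac1r-\frac12)}=q^{\frac{d-k}r-\frac{d-1}2},\]
and \eqref{nec2} follows.

Conversely, \eqref{nec} and \eqref{nec2} define a convex polygon in the
$(1/p,1/r)$ plane. If $k=\frac{d-1}2$, it is the convex hull of
\[(0,0),\quad(1,0),\quad(0,1/r_d),\quad(1/r_d,1/r_d).\]
The estimate is trivial at the first two points, and Theorem \ref{Main1}
gives it at the other two. If $d$ is even, we must add the point
$(\frac12,\frac d{2d+4})$, where the estimate is the theorem \eqref{PX} of
Pham and Xue. The Riesz--Thorin theorem completes the proof. \qed

\end{document}
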